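\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\euler}{\chi_{\mathrm{top}}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\Trop}{Trop}
\newcommand{\fim}{\hfill$\lrcorner$}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{Topological invariance of Newton polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

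\begin{abstract}
Consider an irreducible hypersurface in a complex algebraic torus, with arbitrary singularities and a full-dimensional Newton polytope. We prove that its embedded topological type determines the polytope up to lattice equivalence. If the polytope has lattice width at least three, the homeomorphism type of the complement is enough.

Complements of nondegenerate hypersurfaces are classified up to homeomorphism in all dimensions. So are the hypersurfaces themselves in dimension two, in every odd dimension greater than one and, under a condition on the polytope, in the higher even dimensions. Finally, we recover the tropicalization of any subvariety of a torus from the topology of the complement of a general hyperplane section.
\end{abstract}
\maketitle

\section{Introduction}

Let $\T=(\C^*)^n$, with $n\geq 2$, be the complement of the coordinate hyperplanes in $\P^n$. To a Laurent polynomial $f\in\C[x_1^{\pm1},\dotsc,x_n^{\pm1}]$ we attach its Newton polytope $P_f\subset\R^n$ and the two varieties
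\[
X_f=V(f)\subset\T \qquad\text{and}\qquad U_f=\T\setminus X_f.
\]
Following Fassarella, Medeiros and Salom\~ao \cite{FMS}, we call $U_f$ the \emph{standard complement}. They prove that the toric polar map $T_f$ of the homogenization of $f$ has degree $(-1)^n\euler(U_f)$, and that its multidegrees are, up to sign, the coefficients of the Chern-Schwartz-MacPherson (CSM) class of $U_f$. Like the theorem of Dimca and Papadima on gradient maps \cite{DP03}, the first statement says that an algebraic invariant of $f$ is visible in the topology of a complement. For nondegenerate $f$ this invariant is the normalized volume of $P_f$ \cite{Kou76}. In this paper we ask how much more of $f$ is visible, and we show that the topology sees the whole Newton polytope.

\smallskip

The passage from the polytope to the topology is classical. For nondegenerate $f$, the polytope determines the diffeomorphism type of the pair $(\T,X_f)$, as well as the Hodge numbers \cite{DK86}, a decomposition into pairs of pants \cite{Mik04} and a skeleton \cite{RSTZ14} of $X_f$. The Betti numbers of $X_f$, however, depend only on $n$ and on the volume, and there is no reason for a homeomorphism to respect Hodge structures or toric compactifications.

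The converse problem is a global counterpart of Zariski's question on the topological invariance of the multiplicity \cite{Zar71}. The closest positive results that we know of concern complex surfaces, where the theory of graph manifolds \cite{Neu81} is available. Jiang and Yau \cite{JY98} recover the intersection lattice of a line arrangement from its complement. Braun and N\'emethi \cite{BN07} recover the Newton diagram of a nondegenerate surface singularity, up to a natural equivalence, from its link, provided the link is a rational homology sphere. In higher dimensions one is used to flexibility instead. Projective complete intersections of different multidegrees can be diffeomorphic \cite{LW82}, and a negative answer to Zariski's question has recently been announced \cite{OAI26}.

\smallskip

We now state our results. Two lattice polytopes are \emph{equivalent} if an affine automorphism of $\Z^n$ takes one onto the other. This is the unavoidable ambiguity, coming from invertible monomial transformations and from multiplication of $f$ by monomials. The \emph{lattice width} of $P$ is the least length of an interval $\lambda(P)$, for $\lambda$ a nonzero integral linear form. Our main result is:

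\begin{theorem}\label{thm-intro-1}
Let $f$ and $g$ be irreducible Laurent polynomials, with $\dim P_f=n$. Assume that one of the following holds:
\begin{enumerate}[{\rm(a)}]
\item some homeomorphism of $\T$ takes $X_f$ onto $X_g$;
\item $U_f$ and $U_g$ are homeomorphic, and $P_f$ has lattice width at least $3$.
\end{enumerate}
Then $P_f$ and $P_g$ are equivalent.
\end{theorem}

This is proved in Theorems~\ref{thm-pair} and~\ref{thm-complement}; the former also covers reducible polynomials. Nothing is assumed about the singularities of the hypersurfaces, about their behavior at infinity, or about the behavior of the homeomorphism at infinity.

The proof uses the multivalued functions $x^uf^s$ whose critical points are counted in \cite{FMS}. They define local systems of rank one, and a homeomorphism preserves, up to sign, the intersection form on the cohomology of these local systems. As the exponents tend to zero the form acquires a pole of order $n$. Its leading coefficient is a rational function of $(u,s)$, and the partial fraction decomposition of this function has one summand for each vertex of $P_f$. The residue formulas for such intersection numbers are known for logarithmic forms; see Remarks~\ref{rmk-residue} and~\ref{rmk-amplitude}. Our contribution here is to turn them into a topological invariant and to reconstruct the polytope from it.

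\smallskip

For nondegenerate polynomials we can dispense with the ambient torus. Two facets of a polytope are called \emph{adjacent} if they meet along a face of codimension two.

\begin{theorem}\label{thm-intro-2}
Let $f$ and $g$ be nondegenerate, with Newton polytopes of dimension $n$.
\begin{enumerate}[{\rm(a)}]
\item $U_f$ and $U_g$ are homeomorphic if and only if $P_f$ and $P_g$ are equivalent.
\item Let $n\geq3$. If $n$ is odd and $n\geq5$, assume that $P_f$ is centrally symmetric or that no facet of $P_f$ is adjacent to two parallel facets. Then $X_f$ and $X_g$ are homeomorphic if and only if $P_f$ and $P_g$ are equivalent.
\end{enumerate}
\end{theorem}

The proof is completed in \S\ref{subsection-classification}. Among these varieties, therefore, homeomorphism, diffeomorphism and deformation through nondegenerate hypersurfaces give the same classification. Part (b) is false for $n=2$. We have not been able to remove the extra hypothesis in part (b), nor the width hypothesis in Theorem~\ref{thm-intro-1}(b), and we know of no example in which either is needed.

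\smallskip

The method also applies in any codimension.

\begin{theorem}\label{thm-intro-3}
Let $X\subset\T$ be an irreducible closed subvariety of positive dimension and let $\ell$ be a general polynomial of degree one. The tropicalization of $X$, with its weights, is determined by the topological space $X\setminus V(\ell)$ together with the classes of $x_1,\dotsc,x_n,\ell$ in its first cohomology group.
\end{theorem}

A precise statement is given in Theorem~\ref{thm-tropical}.

\smallskip

The paper is organized as follows. In Section~\ref{section-form} we construct the invariant. In Section~\ref{section-main} we compute it for standard complements and prove Theorem~\ref{thm-intro-1}. Section~\ref{section-nondegenerate} contains the proof of Theorem~\ref{thm-intro-2}. Depending on the parity of $n$, the polytope is rebuilt from its facets, by means of signatures and a theorem of Minkowski (\S\ref{subsection-facets}), or from its edges, by means of a theorem of Whitney (\S\ref{subsection-edges}). Section~\ref{section-applications} deals with tropicalizations, toric polar maps and monomial transformations.

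\section{The intersection form of a very affine variety}\label{section-form}

We first set up the notation. Let $Y$ be an irreducible closed subvariety of an algebraic torus, of dimension $d\geq1$. For a unit $u$ on $Y$, write $[u]\in H^1(Y,\Z)$ for the pullback by $u$ of the standard generator of $H^1(\C^*,\Z)$.

Let $Z$ be a smooth variety with a projective morphism to $Y$. Let $j\colon Z\hookrightarrow\overline Z$ be a \emph{good compactification}, that is, $\overline Z$ is smooth and projective and $E=\overline Z\setminus Z=\bigcup E_i$ is a simple normal crossing divisor. A small positive loop around $E_i$ gives a class $v_i\in H_1(Y,\R)$, and $[u](v_i)$ is the order of $u$ along $E_i$. Some coordinate of the torus has nonzero order along $E_i$, since otherwise the map from $Z$ to the torus would extend to the general point of $E_i$ and would not be proper. In particular $v_i\neq0$.

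For $\alpha\in H^1(Y,\C)$, let $\Lcal_\alpha$ be the local system of free $\C[[t]]$-modules of rank one with monodromy $\gamma\mapsto e^{t\alpha(\gamma)}$. Its reduction modulo $t$ is the constant sheaf $\C$. We call $\alpha$ \emph{general} if it is nonzero on a suitable finite set of classes $v_i$ as above.

\begin{lemma}\label{lemma-iso}
For general $\alpha$, the natural map $\iota\colon H^*_c(Y,\Lcal_\alpha)\to H^*(Y,\Lcal_\alpha)$ becomes an isomorphism after inverting $t$.
\end{lemma}

\begin{proof}
We prove the same statement for every reduced $Z$ projective over $Y$, by induction on $\dim Z$. If $Z$ is smooth and all $\alpha(v_i)\neq0$, the stalks of $Rj_*\Lcal_\alpha$ along $E$ are torsion modules, and the claim follows. In general, take a resolution $Z'\to Z$ which is an isomorphism outside a closed set $W\subset Z$, such that $W$ and its preimage $W'$ have smaller dimension. There is a long exact sequence
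\[
\dotsb\to H^k(Z)\to H^k(Z')\oplus H^k(W)\to H^k(W')\to\dotsb
\]
with coefficients in $\Lcal_\alpha$, and a compatible one with compact supports. Apply the five lemma.
\end{proof}

Thus, for $\tilde a\in H^d(Y,\Lcal_\alpha)$ and $\tilde b\in H^d(Y,\Lcal_{-\alpha})$, we have an intersection number
\[
\langle\tilde a,\tilde b\rangle=\int_Y\iota^{-1}(\tilde a)\cup\tilde b\qquad\in\C((t)).
\]
Since $Y$ is affine, $H^{d+1}(Y,\Lcal_{\pm\alpha})=0$. Hence every class in $H^d(Y,\C)$ lifts to $H^d(Y,\Lcal_{\pm\alpha})$.

From now on, let $Z\to Y$ be a resolution of singularities. A \emph{corner} is a point $p\in\overline Z$ lying on $d$ components of $E$. If $z_1\dotsb z_d=0$ is a local equation of $E$ at $p$, we denote by $\Theta_p\in H_d(Y,\Z)$ the class of the small torus $|z_1|=\dotsb=|z_d|=\delta$. It is well defined up to sign.

\begin{theorem}\label{thm-leading}
Let $\alpha$ be general, and let $\tilde a$ and $\tilde b$ be any lifts of $a,b\in H^d(Y,\C)$. Then $t^d\langle\tilde a,\tilde b\rangle$ lies in $\C[[t]]$. Up to a nonzero factor depending only on $d$, its constant term is
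\begin{equation}\label{eq-B}
B_Y(a,b)(\alpha)=\sum_{\text{corners }p}\ \frac{a(\Theta_p)\,b(\Theta_p)}{\prod_{E_i\ni p}\alpha(v_i)}.
\end{equation}
\end{theorem}

We regard $B_Y$ as a symmetric bilinear form on $H^d(Y,\C)$ whose values are rational functions on $H^1(Y,\C)$. The intersection number involves only the topology and the fundamental class of $Y$, so we get at once:

\begin{corollary}\label{cor-invariance}
Let $h\colon Y\to Y'$ be a homeomorphism between two such varieties, and write $h_*[Y]=\varepsilon[Y']$ with $\varepsilon=\pm1$. Then
\[
B_Y(h^*a,h^*b)(h^*\alpha)=\varepsilon\,B_{Y'}(a,b)(\alpha).
\]
\end{corollary}

\begin{proof}[Proof of Theorem~\ref{thm-leading}]
The intersection number may be computed after pulling back to $Z$. We use perverse sheaves with coefficients in $\C[[t]]$, see \cite{BBD82}. Since $j$ is affine,
\[
Q_!=j_!\Lcal_\alpha[d]\qquad\text{and}\qquad Q_*=Rj_*\Lcal_\alpha[d]
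\]
are perverse. Multiplication by $t$ is injective on them, with cokernels $j_!\C[d]$ and $Rj_*\C[d]$. The cokernel of $Q_!\to Q_*$ is killed by a power of $t$. It follows that, over any open subset of $\overline Z$, a morphism $Q_*\to Q_!$ is determined by its restriction to $Z$. We will show that multiplication by $t^d$ on $Z$ extends to a morphism $\Psi\colon Q_*\to Q_!$, and compute its reduction $\Psi_0$ modulo $t$. Both problems are local, because morphisms of perverse sheaves form a sheaf.

Consider first a punctured disc with monodromy $e^{xt}$, where $x\neq0$. Here $Q_!\subset Q_*$, and the quotient is the skyscraper sheaf $\C_0$ at the origin. Hence $tQ_*\subset Q_!$, so multiplication by $t$ extends to $\psi\colon Q_*\to Q_!$. The reduction of $\psi$ has image $tQ_*/tQ_!\cong\C_0$. For $x=1$, denote this reduction by
\[
\theta\colon Rj_*\C[1]\twoheadrightarrow\C_0\hookrightarrow j_!\C[1].
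\]
The substitution $t\mapsto xt$ is trivial modulo $t$, and shows that for any $x$ the reduction of $\psi$ is $\theta/x$.

Near a point lying on exactly $k$ components of $E$, the complexes $Q_!$ and $Q_*$ are external tensor products of $k$ complexes of this kind and of a constant one. So we may take
\[
\Psi=t^{d-k}\,\psi\boxtimes\dotsb\boxtimes\psi\boxtimes\mathrm{id}.
\]
Thus $\Psi$ exists, and $\Psi_0$ vanishes away from the corners. Near a corner $p$ we have $\Psi_0=\theta^{\boxtimes d}/\prod_{E_i\ni p}\alpha(v_i)$.

The morphism $\theta^{\boxtimes d}$ factors through the skyscraper at $p$, and induces maps
\[
H^d(Z,\C)\to\C\to H^d_c(Z,\C).
\]
Let $V$ be the intersection of $Z$ with a small polydisc around $p$. The first map is the restriction to $V$ followed by an isomorphism $H^d(V,\C)\cong\C$. The second is an isomorphism $\C\cong H^d_c(V,\C)$ followed by extension by zero. So the composite sends $a$ to $c\,a(\Theta_p)$ times the Poincar\'e dual of the small torus, where $c\neq0$ depends only on $d$. Since $t^d\langle\tilde a,\tilde b\rangle=\int_Z\Psi(\tilde a)\cup\tilde b$, reducing modulo $t$ proves the theorem.
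\end{proof}

To read polyhedral information from \eqref{eq-B} we need some facts on cones. Let $W$ be a real vector space with a lattice, and let $\Lambda\subset W$ be a rational subspace of dimension $d$. Let $R_\Lambda$ be the span of the functions $1/\alpha(v_1)\dotsb\alpha(v_d)$ of $\alpha\in W^*_\C$, where $v_1,\dotsc,v_d$ runs over the bases of $\Lambda$. For a pointed rational cone $\sigma$ spanning $\Lambda$, set
\[
I_\sigma(\alpha)=\int_\sigma e^{-\alpha(w)}\,dw,
\]
the measure being normalized by the lattice of $\Lambda$. If $\sigma$ is simplicial with generators $v_i$, then $I_\sigma=|\det(v_1,\dotsc,v_d)|/\prod\alpha(v_i)$. By triangulating, we see that $I_\sigma$ extends to a rational function in $R_\Lambda$.

\begin{lemma}\label{lemma-cones}
\leavevmode
\begin{enumerate}[{\rm(i)}]
\item The sum of the spaces $R_\Lambda$, over all $\Lambda$ of dimension $d$, is direct.
\item The function $I_\sigma$ is nonzero. Its poles are the hyperplanes $\alpha(v)=0$, where $v$ is the primitive generator of a ray of $\sigma$. The restriction of $\alpha(v)I_\sigma$ to such a hyperplane is $I_{\sigma/v}$, where $\sigma/v$ is the image of $\sigma$ in $W/\R v$.
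\end{enumerate}
\end{lemma}

\begin{proof}
Fix $\Lambda$ and a general $\alpha_0\in\Lambda^\perp$. For $\varphi\in R_{\Lambda'}$, the limit of $\delta^d\varphi(\alpha_0+\delta\alpha)$ as $\delta\to0$ is $\varphi(\alpha)$ if $\Lambda'=\Lambda$, and zero otherwise. This proves (i).

The integral $I_\sigma$ is positive on the interior of the dual cone. Triangulate $\sigma$ without adding rays. This shows that there are no other poles than those listed. The simplicial cones containing $v$ project to a triangulation of the pointed cone $\sigma/v$, which gives the formula for the restriction and shows that it is nonzero.
\end{proof}

\begin{remark}\label{rmk-residue}
For classes of logarithmic forms, the sum \eqref{eq-B} is the residue formula for twisted intersection numbers. It is due to Cho and Matsumoto \cite{CM95} in dimension one, to Matsumoto \cite{Mat98} for general arrangements, and to Matsubara-Heo \cite{MH} in general. Its homological counterpart goes back to Kita and Yoshida \cite{KY94}. We need the version above, for arbitrary classes and arbitrary lifts, because a homeomorphism does not act on forms. Lemma~\ref{lemma-cones}(i) is a simple case of the partial fraction decomposition of Brion and Vergne \cite{BV99}.
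\fim
\end{remark}

\section{The Newton polytope and the standard complement}\label{section-main}

\subsection{Basic definitions}

Let $N=H_1(\T,\Z)$ and $M=H^1(\T,\Z)$. We identify $M$ with the lattice of exponents by $m=[x^m]$, so that Newton polytopes lie in $M_\R$ and their inner normal cones lie in $N_\R$. Fix a generator $\omega$ of $H^n(\T,\Z)$. Its restrictions to open subsets are denoted by the same letter.

Let $f=f_1\dotsb f_r$ be a reduced Laurent polynomial, with irreducible factors $f_j$. In the exact sequence
\begin{equation}\label{eq-gysin}
0\to M\to H^1(U_f,\Z)\to H^{\mathrm{BM}}_{2n-2}(X_f,\Z)=\bigoplus_j\Z\,[X_{f_j}]
\end{equation}
the class $[f_j]$ is sent to $[X_{f_j}]$. Hence $H^1(U_f,\Z)=M\oplus\Z[f_1]\oplus\dotsb\oplus\Z[f_r]$ and, dually, $H_1(U_f,\R)=N_\R\oplus\R^r$.

Each vertex $m$ of $P_f=P_{f_1}+\dotsb+P_{f_r}$ is uniquely a sum $m_1+\dotsb+m_r$ of vertices of the summands, and every vertex of a summand occurs in this way. We associate to $m$ the $n$-dimensional subspace
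\[
\Lambda_m=\{(w,\langle m_1,w\rangle,\dotsc,\langle m_r,w\rangle)\mid w\in N_\R\}\qquad\subset H_1(U_f,\R).
\]
Its annihilator has the basis $[f_1]-m_1,\dotsc,[f_r]-m_r$. In particular, distinct vertices give distinct subspaces. For $\eta\in\bigwedge^nH^1(U_f,\Z)$, let $\eta(\Lambda_m)$ be the value of $\eta$ on a lattice basis of $\Lambda_m$ on which $\omega$ takes the value $1$. We also regard $\eta$ as a class in $H^n(U_f,\Z)$, through the cup product.

\subsection{The vertices of the Newton polytope}

Although a resolution of $X_f$ may be very complicated, the class $\omega$ detects only a few of its corners.

\begin{proposition}\label{prop-vertices}
There are functions $J_m\in R_{\Lambda_m}$, indexed by the vertices of $P_f$, such that
\[
B_{U_f}(\omega,\eta)=\sum_m\eta(\Lambda_m)\,J_m\qquad\text{for all }\eta\in\textstyle\bigwedge^nH^1(U_f,\Z).
\]
If $\dim P_f=n$, then every $J_m$ is nonzero.
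\end{proposition}

\begin{proof}
Let $\P_\Sigma$ be a smooth projective toric variety whose fan $\Sigma$ refines the normal fan of $P_f$. Each maximal cone $\tau\in\Sigma$ lies in the normal cone of a unique vertex $m$. At the fixed point of $\tau$, the functions $f_j/x^{m_j}$ are regular and nonzero. So the closure of $X_f$ avoids the fixed points. By embedded resolution, $U_f$ has a good compactification $\overline U$ with a morphism $\pi\colon\overline U\to\P_\Sigma$ which is an isomorphism over a neighborhood of the fixed points.

Let $p\in\overline U$ be a corner, with classes $v_1,\dotsc,v_n$, and let $w_i\in N$ be the image of $v_i$. Then $\omega(\Theta_p)=\pm\det(w_1,\dotsc,w_n)$. Suppose $\pi(p)$ lies in the orbit of the cone $\tau$. The monomials with exponent in the dual cone of $\tau$ are regular at $p$, so all the $w_i$ lie in $\tau$. Therefore $\omega(\Theta_p)=0$ unless $\tau$ is maximal.

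If $\tau$ is maximal, then $p$ is the fixed point of $\tau$, the $w_i$ are the generators of $\tau$, and $[f_j](v_i)=\langle m_j,w_i\rangle$. So $v_1,\dotsc,v_n$ is a lattice basis of $\Lambda_m$, and the contribution of $p$ to \eqref{eq-B} is $\eta(\Lambda_m)/\prod\alpha(v_i)$. Let $J_m$ be the sum of the fractions $1/\prod\alpha(v_i)$ over the maximal cones $\tau$ contained in the normal cone of $m$. This gives the formula.

If $\dim P_f=n$, the normal cone of $m$ is pointed. Then $J_m=I_\sigma\neq0$, where $\sigma$ is the lift of that cone to $\Lambda_m$.
\end{proof}

\begin{corollary}\label{cor-match}
Let $h\colon U_f\to U_g$ be a homeomorphism, with $\dim P_f=n$. Let $m$ be a vertex of $P_f$ such that $(h^*\omega)(\Lambda_m)\neq0$. Then $h_*\Lambda_m=\Lambda_{m'}$ for some vertex $m'$ of $P_g$. In particular, $(h^*\omega)(\Lambda_m)=\pm1$.
\end{corollary}

\begin{proof}
Use $h$ to identify the cohomology rings of $U_f$ and $U_g$, and write $\omega'=h^*\omega$. By Corollary~\ref{cor-invariance}, $B_{U_f}(\omega,\omega')=\pm B_{U_g}(\omega,\omega')$. By Proposition~\ref{prop-vertices} for $f$, the left hand side has a nonzero component in $R_{\Lambda_m}$. By the same proposition for $g$, the right hand side lies in $\sum_{m'}R_{\Lambda_{m'}}$. The first claim now follows from Lemma~\ref{lemma-cones}(i). The second holds because $\omega'(\Lambda_{m'})=1$.
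\end{proof}

\begin{remark}\label{rmk-amplitude}
The function $B_{U_f}(\omega,\omega)$ is the canonical function of a weighted Minkowski sum of the $P_{f_j}$. For polynomials with positive coefficients, its appearance as the self-intersection number of $dx_1\wedge\dotsb\wedge dx_n/x_1\dotsb x_n$ follows from the work of Arkani-Hamed, He and Lam \cite{AHL21} and of Matsubara-Heo \cite{MH}.
\fim
\end{remark}

\subsection{Main result}

The next statement contains Theorem~\ref{thm-intro-1}(a).

\begin{theorem}\label{thm-pair}
Let $f=f_1\dotsb f_r$ and $g$ be reduced Laurent polynomials, with $\dim P_f=n$. Let $h$ be a homeomorphism of $\T$ taking $X_f$ onto $X_g$, and let $A=h^*\in\mathrm{GL}(M)$. Then $g$ has $r$ irreducible factors $g_1,\dotsc,g_r$, and for a suitable ordering of them there are $\varepsilon_j\in\{\pm1\}$ and $c_j\in M$ such that
\[
A(P_{g_j})=\varepsilon_jP_{f_j}+c_j\qquad\text{for }j=1,\dotsc,r.
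\]
\end{theorem}

\begin{proof}
In the last group of \eqref{eq-gysin}, the classes $\pm[X_{f_j}]$ are the primitive classes of minimal support. Hence $h$ matches them with the corresponding classes for $g$. After reordering, the restriction $h\colon U_f\to U_g$ satisfies
\begin{equation}\label{eq-marked}
h^*M=M\qquad\text{and}\qquad h^*[g_j]=\varepsilon_j[f_j]+c_j,\quad\text{with }\varepsilon_j=\pm1,\ c_j\in M.
\end{equation}
The rest of the proof uses only \eqref{eq-marked}.

We have $h^*\omega=\pm\omega$. By Corollary~\ref{cor-match}, for every vertex $m$ of $P_f$ there is a vertex $m'$ of $P_g$ with $h_*\Lambda_m=\Lambda_{m'}$. So the class
\[
h^*([g_j]-m'_j)=\varepsilon_j[f_j]+c_j-Am'_j
\]
annihilates $\Lambda_m$, and must therefore be equal to $\varepsilon_j([f_j]-m_j)$. This says that $Am'_j=\varepsilon_jm_j+c_j$. Letting $m$ vary, we get $\varepsilon_jP_{f_j}+c_j\subset A(P_{g_j})$ for all $j$. In particular $\dim P_g=n$, and the same argument for $h^{-1}$ gives the opposite inclusions.
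\end{proof}

The signs do occur. The homeomorphism $x_i\mapsto1/\bar x_i$ of $\T$ acts trivially on $M$, and it takes $X_f$ onto a hypersurface with Newton polytope $-P_f$. If the factors of $f$ involve disjoint sets of variables, this can be done for each factor separately.

We turn to Theorem~\ref{thm-intro-1}(b). The point is that the topology of $U_f$ singles out the sublattice $M\subset H^1(U_f,\Z)$.

\begin{theorem}\label{thm-complement}
Let $f$ and $g$ be irreducible, and assume that $P_f$ has lattice width at least $3$. If $U_f$ and $U_g$ are homeomorphic, then $P_f$ and $P_g$ are equivalent.
\end{theorem}

\begin{proof}
Note that $\dim P_f=n$. Let $h\colon U_f\to U_g$ be a homeomorphism. The lattice $H^1(U_f,\Z)$ has rank $n+1$ and equals $h^*M\oplus\Z\,h^*[g]$. Let $\lambda\colon H^1(U_f,\Z)\to\Z$ be the coefficient of $h^*[g]$.

For a vertex $m$ of $P_f$, the hyperplane $\Lambda_m$ is the kernel of the primitive class $[f]-m$. So $(h^*\omega)(\Lambda_m)$ is, up to sign, the determinant of a basis of $h^*M$ together with $[f]-m$. That is,
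\[
(h^*\omega)(\Lambda_m)=\pm\lambda([f]-m).
\]
By Corollary~\ref{cor-match}, the integral affine function $m\mapsto\lambda([f])-\lambda(m)$ maps $P_f$ into $[-1,1]$. The hypothesis on the width forces $\lambda(M)=0$. Hence $h^*M=M$, and $h^*[g]\equiv\pm[f]$ modulo $M$. This is \eqref{eq-marked}, and the proof of Theorem~\ref{thm-pair} applies.
\end{proof}

\section{Nondegenerate hypersurfaces}\label{section-nondegenerate}

\subsection{Basic facts}\label{subsection-basic}

For a face $F$ of $P_f$, let $f_F$ be the sum of the terms of $f$ with exponent in $F$. Recall that $f$ is \emph{nondegenerate} if $0$ is a regular value of $f_F\colon\T\to\C$ for every face $F$, including $P_f$ itself. We write $\Vol$ for the normalized lattice volume. The following facts are standard, see \cite{Kho77,Kou76,DK86}.

\begin{enumerate}
\item Let $\P_\Sigma$ be a smooth projective toric variety whose fan refines the normal fan of $P_f$. The closure $\overline X_f\subset\P_\Sigma$ is transverse to all orbits, and so it is a good compactification. Its intersection with the orbit of a cone $\tau$ is defined by $f_F$, where $F$ is the face on which $\tau$ attains its minimum.
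\item The nondegenerate polynomials with a given Newton polytope form a connected family. The pairs $(\T,X_f)$, together with these compactifications, are differentiably locally trivial over it.
\item $\euler(X_f)=(-1)^{n-1}\Vol(P_f)$, the volume being zero if $\dim P_f<n$.
\item If $\dim P_f=n$, then $H^i(\T,\C)\to H^i(X_f,\C)$ is an isomorphism for $i<n-1$.
\end{enumerate}

In \S\S\ref{subsection-basic}--\ref{subsection-edges} we assume that $n\geq3$ and that $f$ and $g$ are nondegenerate, with Newton polytopes of dimension $n$. We set $d=n-1$ and fix a homeomorphism $h\colon X_f\to X_g$, of degree $\varepsilon=\pm1$.

By (4), $M$ has finite index in $H^1(X_f,\Z)$. Also by (4), the preimage of $X_f$ under any isogeny onto $\T$ is connected. So $H^1(X_f,\Z)=M$, and likewise for $g$. After applying an invertible monomial transformation to $g$, we may and will assume that
\[
h^*\colon M\to M\quad\text{is the identity.}
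\]
Then $h$ commutes up to homotopy with the inclusions into $\T$. Our goal is to show that $P_g$ is a translate of $\pm P_f$.

\subsection{Facets and signatures}\label{subsection-facets}

A unitary character $\chi$ of the fundamental group of a torus defines a complex local system $\C_\chi$ of rank one. For a smooth subvariety $Z$ of even dimension, let $\sign(Z,\chi)$ be the signature of the Hermitian form $\int_Za\cup\bar b$ on $H^{\dim Z}_c(Z,\C_\chi)$. Its mean value over all $\chi$ is an $L^2$-signature in the sense of Atiyah \cite{Ati76}.

\begin{lemma}\label{lemma-signature}
Let $k$ be odd and let $Z\subset(\C^*)^k$ be a nondegenerate hypersurface with Newton polytope $F$. The mean value of $\sign(Z,\chi)$ is $\kappa_k\Vol(F)$, where $\kappa_k\neq0$ is the coefficient of $z^k$ in $\tanh z$.
\end{lemma}

\begin{proof}
Compactify $Z$ in $\P_\Sigma$ as in (1). On the open set of those $\chi$ which are nontrivial on all ray generators of $\Sigma$, we have $H^*_c(Z,\C_\chi)=H^*(Z,\C_\chi)$. Since $Z$ is affine, these groups are concentrated in the middle degree. They form a vector bundle with a nondegenerate form, so the signature is locally constant on this open set. It is also bounded for all $\chi$. Hence its mean value is the limit, as $l\to\infty$, of
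\[
l^{-k}\sum_{\chi^l=1}\sign(Z,\chi)=l^{-k}\sign(Z_l),
\]
where $Z_l$ is the preimage of $Z$ under $x\mapsto x^l$.

The closure $\overline Z_l\subset\P_\Sigma$ is a smooth divisor of class $lH$, where $H$ is the class of $\overline Z$ and $H^k=\Vol(F)$. The boundary $\overline Z_l\setminus Z_l$ is a union of unramified covers, of degree at most $l^{k-1}$, of the boundary strata of $\overline Z$. So its Betti numbers are $O(l^{k-1})$, and the image of $H^{k-1}_c(Z_l)$ in $H^{k-1}(\overline Z_l)$ has codimension $O(l^{k-1})$. By Hirzebruch's signature theorem,
\[
\sign(Z_l)=\int_{\P_\Sigma}\tanh(lH)\,L(\P_\Sigma)+O(l^{k-1})=\kappa_k\Vol(F)\,l^k+O(l^{k-1}).\qedhere
\]
\end{proof}

For a primitive vector $v\in N$, let $a_f(v)$ be the normalized volume of the facet of $P_f$ with inner normal $v$, or zero if there is no such facet.

\begin{proposition}\label{prop-facets}
For every primitive $v\in N$ we have
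\[
a_f(v)+a_f(-v)=a_g(v)+a_g(-v).
\]
If $n$ is even, we also have
\[
a_f(v)-a_f(-v)=\varepsilon\,\big(a_g(v)-a_g(-v)\big).
\]
\end{proposition}

\begin{proof}
Choose $\Sigma$ refining both normal fans and containing the rays of $v$ and $-v$. Let $\chi$ be a unitary character of $N/\Z v$ which is nontrivial on the generators of all the other rays. Almost every character of $N/\Z v$ has this property. For $X=X_f$, consider the cohomology at infinity
\[
H^*_\infty(X,\C_\chi)=\varinjlim_{K\text{ compact}}H^*(X\setminus K,\C_\chi)=H^*(E,Rj_*\C_\chi),
\]
where $j\colon X\to\overline X$ is the inclusion and $E$ is the boundary. It is preserved by $h$.

Let $Z_\pm$ be the intersections of $\overline X$ with the orbits of $\pm v$. They are nondegenerate hypersurfaces in tori of dimension $n-1$. The stalks of $Rj_*\C_\chi$ vanish along all the boundary divisors of the other rays. So $Rj_*\C_\chi|_E$ is extended by zero from $Z_+\sqcup Z_-$. Choose $\beta\in M$ with $\langle\beta,v\rangle=1$. Then $x^{\pm\beta}$ is an equation for $Z_\pm$, and $\C_\chi$ extends across $Z_\pm$. Therefore
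\[
H^i_\infty(X,\C_\chi)=\bigoplus_\pm\Big(H^i_c(Z_\pm,\C_\chi)\ \oplus\ \beta\cup H^{i-1}_c(Z_\pm,\C_\chi)\Big).
\]
As in the proof of Lemma~\ref{lemma-signature}, $H^*_c(Z_\pm,\C_\chi)$ is concentrated in degree $d-1$. By (3) its dimension is $a_f(\pm v)$. Hence
\begin{equation}\label{eq-infinity}
H^{d-1}_\infty(X,\C_\chi)=H^{d-1}_c(Z_+,\C_\chi)\oplus H^{d-1}_c(Z_-,\C_\chi),
\end{equation}
and comparing dimensions for $f$ and $g$ gives the first identity.

Now let $n$ be even. Denote by $\partial\colon H^{2d-1}_\infty(X,\C)\to H^{2d}_c(X,\C)$ the connecting map. The formula
\[
(a,b)\mapsto\int_X\partial(\beta\cup a\cup\bar b)
\]
defines a Hermitian form on \eqref{eq-infinity}, which $h$ multiplies by $\varepsilon$. The integral of $\beta$ over a positive loop around $Z_\pm$ is $\pm1$. So, up to a universal sign, this form is the orthogonal sum of the intersection form of $Z_+$ and the negative of the intersection form of $Z_-$. Its signature is $\sign(Z_+,\chi)-\sign(Z_-,\chi)$. By Lemma~\ref{lemma-signature}, the mean value of this number is $\kappa_{n-1}(a_f(v)-a_f(-v))$, and the second identity follows.
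\end{proof}

\begin{corollary}\label{cor-facets}
If $n$ is even, or if $P_f$ is centrally symmetric, then $P_g$ is a translate of $\pm P_f$.
\end{corollary}

\begin{proof}
If $n$ is even, then $a_f(v)=a_g(\varepsilon v)$ for all $v$. By Minkowski's theorem, a full-dimensional polytope is determined up to translation by the normals and the volumes of its facets \cite[\S8.1]{Sch14}. So $P_g$ is a translate of $\varepsilon P_f$.

If $P_f$ is centrally symmetric, move its center to the origin, so that its support function $\phi$ is even. By the first identity of Proposition~\ref{prop-facets}, the normalized mixed volume satisfies
\[
\Vol(P_g,\dotsc,P_g,P_f)=\sum_va_g(v)\phi(v)=\sum_va_f(v)\phi(v)=\Vol(P_f).
\]
By (3), $\Vol(P_f)=\Vol(P_g)$. Hence equality holds in Minkowski's first inequality. This means that the polytopes are homothetic \cite[\S7.2]{Sch14}, and so they are translates.
\end{proof}

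\subsection{Edges and tori}\label{subsection-edges}

When $n$ is odd the mean signature gives no information, and we use the form $B$ instead.

Choose once and for all a primitive generator of each rational line in $M_\R$. For an edge $e$ of $P_f$, let $u_e$ be the chosen generator parallel to $e$, and orient $e$ by it. Up to a monomial, $f_e$ is a polynomial in $x^{u_e}$ whose roots are simple and nonzero. Their number is the lattice length of $e$. Set
\[
S_f=\{(e,c)\mid e\text{ is an edge of }P_f\text{ and }c\text{ is a root of }f_e\}.
\]

Let $\sigma_e$ be the normal cone of $e$. By (1), a corner $p$ of $\overline X_f$ is given by a pair $(e,c)\in S_f$ and a $d$-dimensional cone of $\Sigma$ inside $\sigma_e$. Identify $H_d(\T,\Z)$ with $M$ by means of $\omega$. Then $\Theta_p$ is sent to $\pm u_e$, and we orient it so that the sign is positive. Two cones sharing a wall inside $\sigma_e$ give corners which are joined by a boundary stratum isomorphic to $\C^*$, so their tori are homologous. Hence $\Theta_p$ depends only on $s=(e,c)$, and we denote it by $\gamma_s$. Formula \eqref{eq-B} becomes
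\begin{equation}\label{eq-edges}
B_{X_f}(a,b)=\sum_{s=(e,c)\in S_f}a(\gamma_s)\,b(\gamma_s)\,I_{\sigma_e}.
\end{equation}

\begin{lemma}\label{lemma-relations}
\leavevmode
\begin{enumerate}[{\rm(i)}]
\item Let $m$ be a vertex of $P_f$, and choose a root $c_e$ for each edge $e$ at $m$. There is a class in $H^d(X_f,\Z)$ which takes the value $[e:m]=\pm1$ on $\gamma_{(e,c_e)}$, for each such $e$, and vanishes on all the other $\gamma_s$. Here $[e:m]$ is the incidence number.
\item We have $\sum\lambda_s\gamma_s=0$ in $H_d(X_f,\Q)$ if and only if $\lambda_{(e,c)}=\lambda_e$ depends only on $e$ and $\sum\lambda_e\,e$ is a $1$-cycle of the graph of $P_f$.
\end{enumerate}
\end{lemma}

\begin{proof}
We begin with the `if' part of (ii). Let $F$ be a two-dimensional face, and take a cone of $\Sigma$ of dimension $d-1$ in its normal cone. The corresponding stratum of $\overline X_f$ is a curve with one puncture for each $(e,c)$ with $e\subset F$. Remove small discs around the punctures. The normal $(S^1)^{d-1}$-bundle of the remaining surface is a chain in $X_f$, whose boundary consists of the tori $\gamma_{(e,c)}$. In the two-dimensional orbit containing the curve, the loop around a puncture has the class of the inner normal of $e$ in $F$. A quarter turn takes these normals to the directions of the edges of $\partial F$. So the relation we obtain is
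\begin{equation}\label{eq-face}
\sum_{e\subset F}[F:e]\sum_c\gamma_{(e,c)}=0.
\end{equation}
The cycles $\partial F$ generate all the $1$-cycles of the graph, and the `if' part follows.

For (i), consider the tuples $(f,(c_e))$, where $f$ is nondegenerate with the given polytope and $c_e$ is a root of $f_e$ for each edge $e$ at $m$. For fixed $(c_e)$, these are independent linear conditions on $f$, since the coefficient at the other endpoint of $e$ occurs only in the condition for $e$. So the tuples form an irreducible variety. By (2), it suffices to treat one of them.

Choose $f$ real and nondegenerate, with a negative coefficient at $m$ and positive coefficients at all the other lattice points. By Descartes' rule, $f_e$ has exactly one positive root $c_e$ if $m\in e$, and none otherwise. The set $X_f\cap\R_{>0}^n$ is a closed orientable submanifold of $X_f$ of real dimension $d$. Near a corner over $(e,c)$, the local coordinates $z_i$ can be taken to be monomials. So this submanifold meets the small torus transversely in one point if $c>0$, and misses it otherwise. Its dual class takes values $\nu_e=\pm1$ on the $\gamma_{(e,c_e)}$ and vanishes on the other $\gamma_s$. If $e$ and $\tilde e$ are the two edges at $m$ of a two-dimensional face $F$, then \eqref{eq-face} gives $[F:e]\nu_e+[F:\tilde e]\nu_{\tilde e}=0$. The incidence numbers $[e:m]$ satisfy the same equations, and the graph of the vertex figure is connected. Hence $\nu_e=[e:m]$ up to a common sign, proving (i).

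Finally, evaluating the classes from (i) on a relation gives $\sum_{e\ni m}[e:m]\lambda_{(e,c_e)}=0$, for every vertex and every choice of roots. Varying one root shows that $\lambda_{(e,c)}$ depends only on $e$. The equations then say that $\sum\lambda_e\,e$ is a cycle.
\end{proof}

We say that $h$ \emph{matches the tori} if there is a bijection $s\mapsto s'$ from $S_f$ to $S_g$ such that $h_*\gamma_s=\pm\gamma_{s'}$ in rational homology.

\begin{proposition}\label{prop-whitney}
If $h$ matches the tori, then $P_g$ is a translate of $\pm P_f$.
\end{proposition}

\begin{proof}
Looking at the images in $H_d(\T,\Z)$, we see that the edges of $s$ and $s'$ are parallel and that the sign is positive. So the bijection preserves linear relations among the tori.

By Balinski's theorem \cite{Bal61}, the graph of a polytope of dimension at least three is $3$-connected. In particular, given two edges, some circuit contains the first and not the second. By Lemma~\ref{lemma-relations}(ii), two elements of $S_f$ lie over the same edge if and only if they have the same coefficient in every relation. We thus obtain a bijection between the edges of $P_f$ and those of $P_g$ which preserves directions, lattice lengths and $1$-cycles.

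By Whitney's theorem \cite{Whi33}, a circuit-preserving bijection between the edges of two $3$-connected graphs is induced by a graph isomorphism $\varphi$. Since $1$-cycles are preserved with their signs, $\varphi$ either preserves the orientations of all the edges of a given circuit or reverses all of them. Any two edges lie on a common circuit. Hence $\varphi(m)-\varphi(\tilde m)=\pm(m-\tilde m)$ for all edges $[\tilde m,m]$, with a single sign. It follows that $\varphi(m)=\pm m+c$ for a fixed $c\in M$.
\end{proof}

\begin{proposition}\label{prop-definite}
Assume that $n$ is odd and that no facet of $P_f$ is adjacent to two parallel facets. Then $h$ matches the tori.
\end{proposition}

\begin{proof}
Let $\sigma\neq\tilde\sigma$ be the normal cones of two parallel edges of $P_f$. We claim that if $I_\sigma$ and $I_{\tilde\sigma}$ are proportional, then they are equal.

By Lemma~\ref{lemma-cones}(ii), the rays of the two cones span the same lines. If all the rays are opposite, then $\tilde\sigma=-\sigma$, and $I_{\tilde\sigma}=(-1)^dI_\sigma=I_\sigma$. Otherwise some rays are common and some are opposite. The rays of $\sigma$ are connected through its two-dimensional faces, so there is such a face $\langle v,w\rangle$ with $v$ and $-w$ generating rays of $\tilde\sigma$. By the same lemma, $I_{\sigma/v}$ and $I_{\tilde\sigma/v}$ are proportional, so $\tilde\sigma$ has a face containing $v$ and spanning the plane $\R v+\R w$. The only rays of $\sigma$ in that plane are those of $v$ and $w$, so this face is $\langle v,-w\rangle$. Then the facet with normal $v$ is adjacent to the facets with normals $w$ and $-w$. This is excluded, and the claim is proved.

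Now fix an edge direction $u$, let $\Lambda=u^\perp$, and let $S_f(u)\subset S_f$ consist of the pairs whose edge is parallel to $u$. Let $B_\Lambda$ be the component of $B_{X_f}$ in $R_\Lambda$, that is, the part of the sum \eqref{eq-edges} over $S_f(u)$. At each vertex there is at most one edge parallel to $u$. So, by Lemma~\ref{lemma-relations}(i), the evaluation map
\[
H^d(X_f,\Z)\to\Z^{S_f(u)},\qquad a\mapsto(a(\gamma_s))_s,
\]
is surjective. Its kernel is the radical of $B_\Lambda$. The same holds for $g$. By Corollary~\ref{cor-invariance} and Lemma~\ref{lemma-cones}(i), $h$ induces an isomorphism $\Z^{S_g(u)}\cong\Z^{S_f(u)}$ which preserves the diagonal forms $B_\Lambda$ up to the sign $\varepsilon$.

For a nonzero function $I$, the vectors $a$ such that $B_\Lambda(a,b)\in\C I$ for all $b$ form the sublattice spanned by the basis vectors whose diagonal entry is proportional to $I$. So the isomorphism preserves these sublattices. By the claim, the form on each such sublattice of $\Z^{S_f(u)}$ is a multiple of the standard positive definite form. An orthogonal $\Z$-basis for the standard form coincides with the standard basis up to order and signs. Hence the isomorphism is a signed permutation. Doing this for every direction $u$ proves the proposition.
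\end{proof}

For surfaces no hypothesis is needed. The argument follows the approach of Jiang and Yau \cite{JY98}.

\begin{proposition}\label{prop-surfaces}
If $n=3$, then $h$ matches the tori.
\end{proposition}

\begin{proof}
The surface $X_f$ is the interior of a compact manifold, whose boundary $K_f$ is the boundary of a tubular neighborhood of $\overline X_f\setminus X_f$. By (1), $K_f$ is a union of pieces $C_F\times S^1$, one for each facet $F$, glued along tori representing the classes $\gamma_s$, one for each $s\in S_f$. Here $C_F$ is a connected compact surface of Euler characteristic $-\Vol(F)<0$. The circle fibers of adjacent pieces have linearly independent images in $N$, namely the normals of the two facets. Thus $K_f$ is a Haken graph manifold, and these tori form its JSJ decomposition \cite{JS79,Neu81}.

The homeomorphism $h$ yields an $h$-cobordism between $K_f$ and $K_g$, and hence a homotopy equivalence $K_f\to K_g$ compatible with $h_*$. A homotopy equivalence between closed Haken manifolds is homotopic to a homeomorphism \cite{Wal68}. The JSJ tori are unique up to isotopy, and the proposition follows.
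\end{proof}

\subsection{The classification}\label{subsection-classification}

\begin{proof}[Proof of Theorem~\ref{thm-intro-2}]
If $P_f$ and $P_g$ are equivalent, the pairs $(\T,X_f)$ and $(\T,X_g)$ are diffeomorphic by (2). This gives the `if' part of both statements.

For the converse in (b), apply Corollary~\ref{cor-facets} when $n$ is even or $P_f$ is centrally symmetric. In the remaining cases, combine Proposition~\ref{prop-whitney} with Proposition~\ref{prop-definite} or~\ref{prop-surfaces}.

For the converse in (a), note that $U_f$ is isomorphic to the hypersurface $f(x)-y=0$ in $(\C^*)^{n+1}$. This hypersurface is nondegenerate, and its Newton polytope is the pyramid $\Pi_f$ of height one over $P_f$. Any two facets of a pyramid meet, so none are parallel. By (b), $\Pi_f$ and $\Pi_g$ are equivalent, and we identify them.

If the apexes $q$ and $q'$ coincide, so do the bases, and we are done. Otherwise, let $\lambda$ and $\lambda'$ be the heights above the two bases. These integral affine functions take the value $1$ at $q$ and $q'$ respectively, and vanish at all the other vertices. The integral affine involution
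\[
m\mapsto m+(\lambda(m)-\lambda'(m))(q'-q)
\]
exchanges $q$ and $q'$ and fixes the other vertices. It therefore takes one base onto the other.
\end{proof}

\begin{remark}
Part (b) fails for curves. The unit square and the triangle with vertices $(0,0)$, $(2,0)$, $(0,1)$ both give a sphere with four punctures.
\fim
\end{remark}

\section{Applications}\label{section-applications}

\subsection{General hyperplane sections}

Let $X\subset\T$ be an irreducible closed subvariety of dimension $d\geq1$, possibly singular. Its tropicalization $\Trop(X)\subset N_\R$ is a weighted fan of dimension $d$, considered up to refinement. For each rational subspace $\Lambda$ of dimension $d$, let $\mu_\Lambda\colon\Lambda\to\Z_{\geq0}$ be the function, defined almost everywhere, which is given by the weights on $\Trop(X)\cap\Lambda$ and is zero elsewhere. These functions determine $\Trop(X)$.

\begin{theorem}\label{thm-tropical}
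Let $X,X'\subset\T$ be irreducible closed subvarieties of dimension $d\geq1$, and let $\ell,\ell'$ be general polynomials of degree one. Suppose there is a homeomorphism
\[
h\colon X\setminus V(\ell)\to X'\setminus V(\ell')
\]
with $h^*[\ell']=[\ell]$ and $h^*[x_i]=[x_i]$ for all $i$. Then $\Trop(X)=\Trop(X')$ as weighted fans.
\end{theorem}

\begin{proof}
Choose a nonempty smooth principal open subset $X^\circ\subset X$, so that $X^\circ$ is closed in $\T\times\C^*$. Let $\overline Z$ be a good compactification of $X^\circ$ on which the inclusion into $\P^n$ extends to a morphism. The preimage $Z$ of $\T$ is a resolution of $X$, and $\overline Z$ is a good compactification of $Z$.

For a corner $p$ of the latter compactification, let $w_1,\dotsc,w_d\in N$ be the images of the classes $v_i$. If they are independent, let $\tau_p$ be the cone they generate, and let $i_p$ be the index of $\sum\Z w_i$ in its saturation. The multiplicity formula of geometric tropicalization \cite[\S2]{Cue} for $X^\circ$, combined with the push-forward formula of \cite{ST08} for $X^\circ\to X$, reads
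\begin{equation}\label{eq-weights}
\mu_\Lambda=\sum_{\tau_p\text{ spans }\Lambda}i_p\,\mathbf 1_{\tau_p}.
\end{equation}

By Bertini's theorem, $\overline Z$ is also a good compactification of $Z\setminus V(\ell)$, which is a resolution of $Y=X\setminus V(\ell)$. Take $\xi\in\bigwedge^dM$. We compute $B_Y(\xi,\xi)$ at $\alpha=u+s[\ell]$, with $u\in M_\C$ and $s\in\C$. The corners lying on the hyperplane do not contribute, because a loop around it is trivial in $N$.

Set $m_0=0$, let $m_1,\dotsc,m_n$ be the standard basis of $M$, and put $\phi(w)=\min_k\langle m_k,w\rangle$. At any other corner $p$, some homogeneous coordinate of $\P^n$, say the $k$-th, does not vanish. Then all the $x^{m_j-m_k}$ are regular at $p$, and $\ell/x^{m_k}$ is regular and nonzero there. So $[\ell](v_i)=\phi(w_i)=\langle m_k,w_i\rangle$ for all $i$. The contribution of $p$ is zero if the $w_i$ are dependent. If they span $\Lambda$, it is
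\[
\xi(\Lambda)^2\,i_p\int_{\tau_p}e^{-\langle u,w\rangle-s\phi(w)}\,dw,
\]
where $\xi(\Lambda)$ is the value of $\xi$ on a lattice basis of $\Lambda$. By \eqref{eq-weights},
\[
B_Y(\xi,\xi)=\sum_\Lambda\xi(\Lambda)^2\sum_C\int_C\mu_\Lambda(w)\,e^{-\langle u,w\rangle-s\phi(w)}\,dw,
\]
where $C$ runs over the maximal cones on which $\phi|_\Lambda$ is linear, and each integral is understood as a rational function.

The cones $C$ are the normal cones of the vertices of a full-dimensional polytope in $\Lambda^*$, namely the image of the standard simplex. So they are pointed. The term of $(\Lambda,C)$ lies in $R_\Gamma$, where $\Gamma\subset N_\R\oplus\R$ is the span of the graph of $\phi|_C$, and distinct pairs $(\Lambda,C)$ give distinct subspaces $\Gamma$. Given $\Lambda$, choose $\xi$ with $\xi(\Lambda)\neq0$. By Corollary~\ref{cor-invariance} and Lemma~\ref{lemma-cones}(i), the functions $\mu_\Lambda$ and $\varepsilon\mu'_\Lambda$ have the same Laplace transform on each $C$, where $\mu'_\Lambda$ refers to $X'$. The Laplace transform is injective on bounded functions supported in a pointed cone. Hence $\mu_\Lambda=\varepsilon\mu'_\Lambda$ for all $\Lambda$, and $\varepsilon=1$ because the weights are positive.
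\end{proof}

In particular, the closures of $X$ and $X'$ in $\P^n$ have the same degree.

\subsection{Toric polar maps}

By \cite[Theorem~2.1]{FMS}, the degree of $T_f$ depends only on the homeomorphism type of $U_f$. The other multidegrees cannot, because they change under invertible monomial transformations \cite[\S4.3]{FMS}. In the nondegenerate case this is the only obstruction.

\begin{corollary}
Let $f$ and $g$ be nondegenerate, with Newton polytopes of dimension $n$ and homeomorphic standard complements. After an invertible monomial transformation is applied to $g$, the standard complements have the same CSM class in $A_*\P^n$, and the maps $T_f$ and $T_g$ have the same multidegrees.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm-intro-2}(a) we may assume $P_f=P_g$. Choose $\P_\Sigma$ as in \S\ref{subsection-basic}, dominating $\P^n$. By \cite{Alu99}, the CSM class of $U_f$ is the push-forward of the total Chern class of the logarithmic tangent bundle of its compactification $\P_\Sigma$. This Chern class is $(1+[\overline X_f])^{-1}$, and it depends only on $P_f$. The CSM class determines the multidegrees by \cite[Theorem~3.4]{FMS}.
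\end{proof}

\begin{example}
For $k\geq1$, the homogeneous polynomials
\[
(x_0+x_1)^k+x_1^{k-1}x_2+\dotsb+x_{n-1}^{k-1}x_n
\]
are irreducible and have birational toric polar maps \cite[\S4.3]{FMS}. So all their standard complements have the same Euler characteristic. Their Newton polytopes are iterated pyramids of height one over a segment of length $k$, and have normalized volume $k$. By Theorem~\ref{thm-intro-1}(a), no two of these hypersurfaces have the same embedded topological type in $\T$.
\fim
\end{example}

\begin{example}
Consider the intersection with $\T$ of a general hypersurface of multidegree $(k_1,\dotsc,k_n)$ in $(\P^1)^n$, where $n\geq3$ and all $k_i\geq1$. Its Betti numbers depend only on the product $k_1\dotsb k_n$. Since a box is centrally symmetric, its homeomorphism type determines the $k_i$ up to order.

Likewise, the $473\,800\,776$ reflexive polytopes of dimension four \cite{KS00} give nondegenerate affine threefolds no two of which are homeomorphic. These are the open parts of the Calabi--Yau hypersurfaces in toric fourfolds.
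\fim
\end{example}

\subsection{Monomial transformations}

Every element of $\mathrm{GL}(M)$ is induced by a monomial transformation of $\T$. By a theorem of Bergman \cite{Ber71}, only finitely many monomial transformations preserve a hypersurface with full-dimensional Newton polytope. Passing to homeomorphisms does not change this.

\begin{corollary}
Let $f$ be any Laurent polynomial with $\dim P_f=n$. The group of homeomorphisms of $\T$ preserving $X_f$ acts on $H^1(\T,\Z)$ through a finite group.
\end{corollary}

\begin{proof}
We may assume that $f=f_1\dotsb f_r$ is reduced. Consider the differences $m-\tilde m$, where $m$ and $\tilde m$ are vertices of the same polytope $P_{f_j}$. They form a finite set which spans $M_\R$, and by Theorem~\ref{thm-pair} the group permutes this set.
\end{proof}

\end{document}
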